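\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,esint,hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\tr}{trace}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\mo}{mo}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator*{\osc}{osc}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}
\title[Sharp second derivative estimates]{Sharp interior second derivative estimates for the linearized Monge--Amp\`ere equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\phi$ be convex with $0<\lambda\le\det D^2\phi\le\Lambda$, and let $u$ solve $\tr(\Phi D^2u)=f$, where $\Phi=\cof D^2\phi$. When $\det D^2\phi$ is continuous, we show that the Hessian of $u$, measured in the metric $D^2\phi$, is locally in $L^q$ whenever $f\in L^q$ and $1<q<\infty$. This gives interior $W^{2,p}$ estimates for all $p<q$ and removes the condition $q>n$ from a theorem of Guti\'errez and Nguyen. For $q\le2$ the bound is independent of the modulus of continuity of $\det D^2\phi$, and so is the resulting $W^{2,p}$ estimate for some $p>2/3$. If $|\det D^2\phi-1|\le\eps$, exponents of order $1/\eps$ are admissible. Examples show that the condition $p<q$, the numbers $2$ and $2/3$, and the order $1/\eps$ are optimal.
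\end{abstract}
\maketitle

\section{Introduction}

If $A(x)$ is continuous and uniformly elliptic, then by the Calder\'on--Zygmund theory the second derivatives of a solution of $\tr(A(x)D^2u)=f$ are locally in $L^q$ as soon as $f$ is, for every $1<q<\infty$; see \cite[Chapter 9]{GiT}. For the Monge--Amp\`ere equation $\det D^2\phi=g$, Caffarelli \cite{C} obtained interior $W^{2,p}$ estimates for all finite $p$ when $g$ is positive and continuous. If $g$ merely lies between two positive constants, there is a $W^{2,1+\delta}$ estimate \cite{DF1,DFS,Sch}, and $\delta$ may be arbitrarily small \cite{W}.

This paper deals with the linearization of the latter equation. Let $n\ge2$ and assume:

\medskip
\noindent$(\mathbf H)$\quad\emph{$\Omega$ is a convex domain with $B_1\subset\Omega\subset B_n$, and $\phi\in C(\overline\Omega)$ is the convex Aleksandrov solution of $\det D^2\phi=g$ in $\Omega$, $\phi=0$ on $\partial\Omega$, where $0<\lambda\le g\le\Lambda$.}

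\medskip
\noindent The linearized Monge--Amp\`ere equation is
\begin{equation}\label{LMA}
\cL_\phi u:=\tr(\Phi D^2u)=f,\qquad\Phi:=\cof D^2\phi.
\end{equation}
It occurs in affine geometry, in Abreu's equation and in the semigeostrophic system; see \cite{L}. Although it is not uniformly elliptic, it has a Harnack inequality on the sections of $\phi$, due to Caffarelli and Guti\'errez \cite{CG}.

The first bound on second derivatives is that of Guti\'errez and Tournier \cite{GT}. For $\phi,u\in C^2$ they estimated $\|D^2u\|_{L^p(\Omega')}$ by $\|u\|_{L^\infty}+\|f\|_{L^n}$, with a small exponent $p=p(n,\lambda,\Lambda)>0$. For continuous $g$, Guti\'errez and Nguyen \cite[Theorem 1.1]{GN} proved
\begin{equation}\label{old}
\|D^2u\|_{L^p(\Omega')}\le C\big(\|u\|_{L^\infty(\Omega)}+\|f\|_{L^q(\Omega)}\big),\qquad q>\max\{n,p\}.
\end{equation}
They also obtained \eqref{old} when $\|g-1\|_{L^\infty}$ is sufficiently small, which confirmed a conjecture in \cite{GT}. The estimate was later extended up to the boundary by Le and Nguyen \cite{LN}, and to the VMO densities of Huang \cite{H} by Tang and Zhang \cite{TZ}. Both works keep the condition $q>\max\{n,p\}$.

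Our aim is to find the exact range of exponents. The quantity that obeys a Calder\'on--Zygmund estimate without loss turns out to be the \emph{relative Hessian}
\[
\cH_\phi u:=(D^2\phi)^{-1/2}\,D^2u\,(D^2\phi)^{-1/2}.
\]
Its Hilbert--Schmidt norm is affine invariant, and $\cL_\phi u=g\tr\cH_\phi u$. The main result is the following.

\begin{theorem}\label{main}
Assume $(\mathbf H)$ with $g\in C(\Omega)$. Let $u\in W^{2,r}_{loc}(\Omega)$, for some $r>1$, satisfy \eqref{LMA} almost everywhere. Let $\Omega'\Subset\Omega$, $1<q<\infty$ and $0<p<q$.

\emph{(i)} We have
\begin{align}
\|\cH_\phi u\|_{L^q(\Omega')}&\le C\big(\|u\|_{L^1(\Omega)}+\|f\|_{L^q(\Omega)}\big),\label{rel}\\
\|D^2u\|_{L^p(\Omega')}&\le C'\big(\|u\|_{L^1(\Omega)}+\|f\|_{L^q(\Omega)}\big).\label{euc}
\end{align}
Here $C$ depends only on $n,\lambda,\Lambda,q,\dist(\Omega',\partial\Omega)$ and the modulus of continuity of $g$, and $C'$ depends in addition on $p$.

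\emph{(ii)} If $q\le2$, then $C$ is independent of the modulus of continuity of $g$. So is $C'$ if moreover $\frac1p\ge\frac1q+\frac1{1+\delta}$, where $\delta=\delta(n,\lambda,\Lambda)>0$. For $q=2$ this allows an exponent $p>2/3$.
\end{theorem}

Part (i) contains \eqref{old}, and part (ii) replaces the small exponent of \cite{GT} by one larger than $2/3$ in every dimension. We also obtain a quantitative form of the conjecture in \cite{GT}.

\begin{theorem}\label{rate}
There is $c=c(n)>0$ with the following property. Let $1<q<\infty$, and assume $(\mathbf H)$ with $g$ measurable and $|g-1|\le\eps\le c/q$. Then \eqref{rel} holds for all solutions $u\in W^{2,2}_{loc}(\Omega)$ of \eqref{LMA}. If also $0<p<q$ and $\eps\le c(\frac1p-\frac1q)$, then \eqref{euc} holds. The constants depend only on $n$, the exponents and $\dist(\Omega',\partial\Omega)$.
\end{theorem}

These results are sharp in the following sense.

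\begin{theorem}\label{sharp}
Let $n\ge2$ and $\Omega=B_1$.

\emph{(a)} There is $\phi$ satisfying $(\mathbf H)$ with $g$ continuous such that, for every $1<q<\infty$, no estimate \eqref{euc} with $p=q$ and $\Omega'=B_{1/2}$ holds for all smooth $u$.

\emph{(b)} Given $p>2/3$ and $q>2$, there are $\lambda,\Lambda$ and $\phi_k,u_k\in C^\infty(\overline{B_1})$ such that $\phi_k$ satisfies $(\mathbf H)$, $\cL_{\phi_k}u_k=0$, $|u_k|\le1$, and
\[
\|D^2u_k\|_{L^p(B_{1/2})}\to\infty,\qquad\|\cH_{\phi_k}u_k\|_{L^q(B_{1/2})}\to\infty.
\]

\emph{(c)} If $0<\eps\le1/2$ and $p,q\ge30/\eps$, then \emph{(b)} holds with $\lambda=1-\eps$ and $\Lambda=1+\eps$.
\end{theorem}

In particular, two-sided bounds on $g$ give no $W^{2,1}$ estimate for \eqref{LMA}, even in the plane. This contrasts with the $W^{2,1}$ estimate for $\phi$, and with the planar $C^{1,\alpha}$ estimate for $\cL_\phi u=0$ recently proved by Wang and Zhou \cite{WZ}. We do not determine the best exponents for a fixed ratio $\Lambda/\lambda$.

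The proofs in \cite{GT,GN} rest on the Aleksandrov maximum principle, which accounts for the role of $L^n$ there. We start instead from the fact that the second variation of $\int\det D^2\phi$ is a boundary term. This gives an $L^2$ bound for $\cH_\phi u$ with constant one, for every convex $\phi$. The bound cannot be localized with a cutoff function, because $\cL_\phi$ of a cutoff is not under control in $L^2$. We therefore show by duality that a local solution extends to a compactly supported function at the price of a bounded error in $f$. A Calder\'on--Zygmund decomposition then covers $1<q<2$. For large $q$, the same $L^2$ bound shows that the relative mean oscillation of $D^2\phi$ on small sections is at most proportional to the oscillation of $g$, and we conclude with a Fefferman--Stein inequality.

Two by-products may be mentioned. For smooth $\phi$, only the mean oscillation of $g$ on sections enters the estimates (Theorem \ref{apriori}), so the a priori form of the interior estimate in \cite{TZ} is improved as well. We also get $D^2\phi\in L^{c/\eps}_{loc}$ in all dimensions when $|g-1|\le\eps$ with $\eps$ small. In the plane, the exact exponent for $D^2\phi$ has been found by Lu, Yan, Yu and Zhou \cite{LYYZ}.

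Section \ref{sec2} collects facts about sections and solutions. Section \ref{sec3} treats $1<q\le2$. Section \ref{sec4} treats $q>2$ and ends with the proofs of Theorems \ref{main} and \ref{rate}. The examples are in Section \ref{sec5}.

\section{Preliminary results}\label{sec2}

Constants depending only on $n,\lambda,\Lambda$ are called structural and are denoted by $c,C$. Subscripts indicate further dependence. We write $|X|$ for the Hilbert--Schmidt norm, $X:Y=\tr(XY)$ for symmetric matrices, and
\[
v_S:=\fint_Sv,\qquad\mo(v,S):=\inf_{a\in\R}\fint_S|v-a|.
\]
Until the proofs of Theorems \ref{main} and \ref{rate}, $\phi$ is smooth. We abbreviate $\cL=\cL_\phi$ and $\cH=\cH_\phi$. Since $\Phi$ is divergence free, $\cL v=\dv(\Phi\nabla v)$.

\subsection{Sections and normalization}
The facts in this subsection can be found in \cite[Chapter 3]{G} and \cite[Chapter 5]{L}. The sections of $\phi$ are
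\[
S(x,t):=\{z:\phi(z)<\phi(x)+\nabla\phi(x)\cdot(z-x)+t\}.
\]
Those compactly contained in the domain satisfy $ct^{n/2}\le|S(x,t)|\le Ct^{n/2}$.

Put $U_a:=\{\phi<a\}$. We say that $\phi$ is in \emph{standard position} if it is smooth and convex near $\overline{U_6}$, with $\lambda\le g\le\Lambda$, $\phi(0)=0$, $\nabla\phi(0)=0$ and $B_c\subset U_1\subset U_6\subset B_C$. Let $S(x,6t)$ be compactly contained in the domain of $\phi$, and let $\ell$ be the tangent plane at $x$. By John's lemma there is a matrix $A$ with $\det A=t^{n/2}$ such that $t^{-1}(\phi-\ell)(x+Ay)$ is in standard position. We call this \emph{normalizing} $S(x,6t)$. If $u$ is replaced by $t^{-1}u(x+Ay)$, then $g$, $\cL u$ and $|\cH u|$ keep their values at corresponding points.

In standard position, the following hold with structural constants $t_0>0$, $\kappa>1$ and $\mu\in(0,1/2]$.
\begin{itemize}
\item[(P1)] $|\nabla\phi|\le C$ in $U_5$. Hence $\dist(\partial U_a,\partial U_{a'})\ge c|a-a'|$ for $0<a,a'\le5$, and $\int_{U_4}\Delta\phi\le C$.
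\item[(P2)] If $x\in U_4$ and $t\le\kappa t_0$, then $S(x,t)\subset U_5\cap B_{Ct^\mu}(x)$. If also $x\in U_3$, then $S(x,t)\Subset U_4$.
\item[(P3)] Any family of sections with centers in $U_3$ and heights at most $t_0$ has a countable disjoint subfamily $\{S(x_i,t_i)\}$ such that the sections $S(x_i,\kappa t_i)$ cover the union of the family.
\end{itemize}
By (P3), the maximal operator
\[
\cM v(z):=\sup\Big\{\fint_{S(x,t)}|v|:\ z\in S(x,t),\ x\in U_3,\ t\le t_0\Big\},\qquad\sup\emptyset:=0,
\]
is of weak type $(1,1)$. Thus its norm on $L^s(U_4)$ has a structural bound for all $s\ge8/7$, and Lebesgue's differentiation theorem holds along sections.

\subsection{Solutions of the linearized equation}
From here to the end of Subsection \ref{sub42}, $\phi$ is in standard position. By the Harnack inequality of \cite{CG}, there is a structural $\alpha>0$ such that, if $\cL v=0$ in $S(x,t)\Subset U_6$, then
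\begin{equation}\label{CG}
\osc_{S(x,\theta t)}v\le C\theta^\alpha\osc_{S(x,t)}v\qquad(0<\theta<1).
\end{equation}
We need two standard consequences.

\begin{lemma}\label{locbd}
Let $N=n/(2\mu)$. If $\cL v=0$ in an open set $R\subset U_4$, then
\[
|v(x)|\le C\dist(x,\partial R)^{-N}\|v\|_{L^1(R)}\qquad(x\in R).
\]
If $\cL v=0$ in $S(x,t)\Subset U_6$, then
\begin{equation}\label{oscmo}
\osc_{S(x,\theta t)}v\le C\theta^\alpha\mo(v,S(x,t))\qquad(0<\theta\le1/6).
\end{equation}
\end{lemma}

\begin{proof}
By exhausting $R$ we may suppose $v$ bounded. Let $d=\dist(\cdot,\partial R)$ and $Q=\sup_Rd^N|v|$. For $x\in R$ and $t=c\,d(x)^{1/\mu}$, (P2) gives $S(x,t)\subset B_{d(x)/2}(x)$. Comparing $v(x)$ with its mean on $S(x,\theta t)$ and using \eqref{CG}, we get
\[
d(x)^N|v(x)|\le C\theta^{-n/2}\|v\|_{L^1(R)}+C\theta^\alpha Q.
\]
A small structural $\theta$ gives the first claim. For the second, normalize $S(x,t)$, apply the first claim to $v-a$ in $R=U_2$, and use \eqref{CG} in $U_1$.
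\end{proof}

For $f\in L^r(U_4)$ with $1<r<\infty$, let $\cG f$ be the unique solution of $\cL v=f$ in $W^{2,r}(U_4)\cap W^{1,r}_0(U_4)$; see \cite[Theorem 9.15]{GiT}. Since $\cL\phi=ng\ge n\lambda$, comparison with multiples of $4-\phi$ shows that $\|\cG f\|_\infty\le C\|f\|_\infty$. The operator $\cG$ is symmetric, so
\begin{equation}\label{L1}
\|\cG f\|_{L^1(U_4)}\le C\|f\|_{L^1(U_4)}.
\end{equation}

\section{$L^q$ estimates for $1<q\le2$}\label{sec3}

In this section only the bounds $\lambda\le g\le\Lambda$ are used.

\subsection{The $L^2$ estimate and its localization}
For $\psi=|x|^2/2$ the next lemma is the classical Miranda--Talenti inequality; see \cite[Chapter 3]{Gr}. The underlying identity for mixed discriminants is familiar in the theory of mixed volumes; compare \cite{SvH,M}.

\begin{lemma}\label{MT}
Let $D$ be a smooth bounded convex domain and $\psi\in C^\infty(\overline D)$ with $D^2\psi>0$ on $\overline D$. Then for $v\in W^{2,2}(D)\cap W^{1,2}_0(D)$,
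\[
\int_D|\cH_\psi v|^2\det D^2\psi\le\int_D(\tr\cH_\psi v)^2\det D^2\psi.
\]
\end{lemma}

\begin{proof}
By density we may take $v\in C^\infty(\overline D)$ with $v=0$ on $\partial D$. The symmetric matrix $Y=\frac d{ds}\big|_{s=0}\cof(D^2\psi+sD^2v)$ is divergence free, and
\begin{equation}\label{second}
Y:D^2v=\frac{d^2}{ds^2}\Big|_{s=0}\det(D^2\psi+sD^2v)=\big[(\tr\cH_\psi v)^2-|\cH_\psi v|^2\big]\det D^2\psi.
\end{equation}
Let $\nu$ be the outer normal. As $\nabla v=v_\nu\nu$ on $\partial D$, we have $\int_DY:D^2v=\int_{\partial D}v_\nu\,Y\nu\cdot\nu$. Denote by $X'$ the restriction of a quadratic form $X$ to the tangent space. Then $(\cof X)\nu\cdot\nu=\det X'$, and $(D^2v)'=v_\nu\,\mathrm{II}$, where $\mathrm{II}\ge0$ is the second fundamental form. Hence
\[
v_\nu\,Y\nu\cdot\nu=v_\nu^2\,\cof\big((D^2\psi)'\big):\mathrm{II}\ge0.\qedhere
\]
\end{proof}

It follows that the operator $Tf:=\cH\cG f$ satisfies
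\begin{equation}\label{L2}
\|Tf\|_{L^2(U_4)}\le\lambda^{-1}\|f\|_{L^2(U_4)}.
\end{equation}
The following lemma takes the place of a cutoff function.

\begin{lemma}\label{ext}
Let $u\in W^{2,r}(U_4)$, $1<r<\infty$, and $f=\cL u$. There is $\tilde u\in W^{2,r}(U_4)$ such that $\tilde u=u$ in $U_1$, $\tilde u=0$ outside $U_3$, and
\[
|\cL\tilde u|\le|f|+C\big(\|u\|_{L^1(U_4)}+\|f\|_{L^1(U_4)}\big)\quad\text{a.e.}
\]
\end{lemma}

\begin{proof}
\textbf{Claim.} Let $a\in\{1,2\}$ and $R=U_{a+1}\setminus\overline{U_a}$. If $h\in W^{2,r}(U_4)$ and $\cL h=0$ in $R$, then there is $\tilde h\in W^{2,r}(U_4)$ with $\tilde h=h$ in $U_a$, $\tilde h=0$ outside $U_{a+1}$, and $|\cL\tilde h|\le C\|h\|_{L^1(R)}$ in $R$.

The lemma follows from the claim. Indeed, apply it to $\cG(f\chi_{U_2})$ with $a=2$ and to $u-\cG(f\chi_{U_2})$ with $a=1$, add the results, and use \eqref{L1}.

To prove the claim, let $\eta,\zeta$ be fixed smooth functions of $\phi$ as follows. We take $\eta=1$ where $\phi\le a+\frac25$ and $\eta=0$ where $\phi\ge a+\frac35$. We take $\zeta=1$ between these two levels, and $\zeta=0$ outside $K=\{a+\frac15\le\phi\le a+\frac45\}$. Since
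\[
\int_{U_4}\Phi\nabla\phi\cdot\nabla\phi=\int_{U_4}(4-\phi)\,ng\le C,
\]
both $\int\Phi\nabla\eta\cdot\nabla\eta$ and $\int\Phi\nabla\zeta\cdot\nabla\zeta$ are at most $C$.

Let $\mathcal X$ be the space of smooth integrable solutions of $\cL v=0$ in $R$. It contains $h|_R$. For $v\in\mathcal X$, Caccioppoli's inequality, (P1) and Lemma \ref{locbd} give
\[
\int\zeta^2\,\Phi\nabla v\cdot\nabla v\le4\sup_Kv^2\int\Phi\nabla\zeta\cdot\nabla\zeta\le C\|v\|^2_{L^1(R)}.
\]
The function $F:=\chi_R\,\cL(\eta h)=\dv(h\Phi\nabla\eta)+\Phi\nabla\eta\cdot\nabla h$ belongs to $C_c^\infty(R)$. By the Cauchy--Schwarz inequality, for $v\in\mathcal X$,
\[
\Big|\int_RFv\Big|=\Big|\int_R\Phi\nabla\eta\cdot(v\nabla h-h\nabla v)\Big|\le C\|h\|_{L^1(R)}\|v\|_{L^1(R)}.
\]
The Hahn--Banach theorem provides $\tilde F\in L^\infty(R)$ with $|\tilde F|\le C\|h\|_{L^1(R)}$ and $\int_R(\tilde F-F)v=0$ for all $v\in\mathcal X$. Extend $\tilde F$ by zero and set
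\[
\tilde h:=\eta h+\cG(\tilde F-F).
\]
Then $\cL\tilde h=\tilde F$ in $R$. If $\psi\in C_c^\infty(U_4\setminus\overline R)$, then $\cG\psi|_R\in\mathcal X$, so
\[
\int\psi\,\cG(\tilde F-F)=\int_R(\tilde F-F)\,\cG\psi=0.
\]
Thus $\tilde h=\eta h$ outside $\overline R$, which proves the claim.
\end{proof}

\subsection{A weak type estimate}
We first check a H\"ormander condition for $T$.

\begin{lemma}\label{horm}
Let $x\in U_3$ and $t\le t_0$. If $b\in L^2$ vanishes outside $S(x,t/6)$ and $\int b=0$, then $\int_{U_4\setminus S(x,t)}|Tb|\le C\|b\|_{L^1}$.
\end{lemma}

\begin{proof}
Let $T^*$ be the $L^2$ adjoint of $T$, which acts on symmetric matrix fields. If $Y$ vanishes in an open set $O$, then $\int(T^*Y)\cL\psi=\int Y:\cH\psi=0$ for all $\psi\in C_c^\infty(O)$. By Weyl's lemma, $T^*Y$ is then a smooth solution of $\cL v=0$ in $O$.

Now let $|Y|\le1$, $v=T^*Y$, and $m(s)=\mo(v,S(x,s))$ for $s\le t_0$. The function $v_1=T^*(Y\chi_{S(x,s)})$ satisfies $\fint_{S(x,s)}|v_1|\le C$ by \eqref{L2}, and $\cL(v-v_1)=0$ in $S(x,s)$. So \eqref{oscmo} gives
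\[
m(\theta s)\le C\theta^\alpha(m(s)+1)+C\theta^{-n/2}\le\tfrac12m(s)+C
\]
for a suitable structural $\theta$. Also $m\le C$ on $[\theta t_0,t_0]$ by \eqref{L2}. Hence $m\le C$ on $(0,t_0]$.

If in addition $Y=0$ in $S(x,t)$, then \eqref{oscmo} yields $\osc_{S(x,t/6)}v\le C$. Therefore $|\int Tb:Y|=|\int bv|\le C\|b\|_{L^1}$. Take the supremum over such $Y$.
\end{proof}

\begin{proposition}\label{small}
Let $1<q\le2$. If $u\in W^{2,r}(U_4)$ for some $r>1$, then
\begin{equation}\label{local}
\|\cH u\|_{L^q(U_1)}\le C_q\big(\|u\|_{L^1(U_4)}+\|\cL u\|_{L^q(U_4)}\big).
\end{equation}
\end{proposition}

\begin{proof}
We first show that, for $f\in L^2$ vanishing outside $U_3$,
\begin{equation}\label{weak}
|\{|Tf|>\tau\}|\le C\tau^{-1}\|f\|_{L^1}\qquad(\tau>0).
\end{equation}
Since $|U_4|\le C$, we may assume that $\tau$ exceeds a large structural multiple of $\|f\|_{L^1}$. Then $\fint_{S(x,t)}|f|<\tau$ for $x\in U_3$ and $t_0/(6\kappa)\le t\le t_0$. For almost every $x$ with $|f(x)|>\tau$, there is a largest $t\le t_0$ with $\fint_{S(x,t)}|f|=\tau$.

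By (P3) we can select from these sections disjoint ones $S_i=S(x_i,t_i)$ such that the $S_i^*=S(x_i,\kappa t_i)$ cover almost all of $\{|f|>\tau\}$. We have $\sum|S_i|\le\|f\|_{L^1}/\tau$ and $\fint_{S_i^*}|f|\le\tau$. Partition $\bigcup S_i^*$ into measurable sets $Q_i$ with $S_i\subset Q_i\subset S_i^*$, and put
\[
b_i=(f-f_{Q_i})\chi_{Q_i},\qquad f_0=f-\sum b_i.
\]
Then $|f_0|\le C\tau$ and $\|f_0\|_{L^1}\le\|f\|_{L^1}$. By \eqref{L2} and Lemma \ref{horm},
\[
|\{|Tf|>\tau\}|\le\frac C{\tau^2}\|f_0\|_{L^2}^2+\sum|S(x_i,6\kappa t_i)|+\frac C\tau\sum\|b_i\|_{L^1},
\]
and \eqref{weak} follows.

By Marcinkiewicz interpolation, $T$ maps $L^q(U_3)$ to $L^q(U_4)$ with norm at most $C_q$. The function $\tilde u$ of Lemma \ref{ext} equals $\cG\cL\tilde u$. Hence $\cH u=T\cL\tilde u$ in $U_1$, and \eqref{local} follows.
\end{proof}

\section{$L^q$ estimates for $q>2$}\label{sec4}

We now assume, with $\eps>0$ below a small structural constant, that
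\[
(\mathbf O_\eps)\qquad\fint_S|g-g_S|^2\le\eps^2\quad\text{for every section }S\Subset U_6.
\]
This condition is preserved when a section contained in $U_6$ is normalized. To reach exponents of order $1/\eps$, the error terms must be kept linear in $\eps$.

\subsection{Oscillation of $D^2\phi$ on small sections}
Put $\Psi(s)=\min\{s,s^2\}$. For a positive definite matrix $M$, let $|\cdot|_M$ be the norm of a covariant tensor with respect to the scalar product $M$. For matrices, $|X|_M=|M^{-1/2}XM^{-1/2}|$.

\begin{lemma}\label{compare}
Assume $(\mathbf O_\eps)$. Let $S\Subset U_6$ be a section and let $w$ be the convex solution of $\det D^2w=g_S$ in $S$, $w=\phi$ on $\partial S$. Then
\[
\fint_S\Psi\big(|\cH_w(\phi-w)|\big)\le C\eps^2,\qquad\text{and hence}\qquad\fint_S|\cH_w(\phi-w)|\le C\eps.
\]
\end{lemma}

\begin{proof}
The section is smooth and uniformly convex, so $w\in C^\infty(\overline S)$ by \cite{CNS}. By Lemma \ref{MT} and \eqref{second}, the function $V(s)=\int_S\det D^2(w+s(\phi-w))$ is convex on $[0,1]$. Since $V(0)=V(1)$, we get $V'(0)\le0$. In terms of the eigenvalues $a_i>0$ of $\cH_w\phi$, this reads $\int_S\sum(a_i-1)\le0$. As $\prod a_i=g/g_S$,
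\[
\fint_S\sum_i(a_i-1-\log a_i)\le-\fint_S\log\frac g{g_S}=\fint_S\Big(\frac g{g_S}-1-\log\frac g{g_S}\Big)\le C\eps^2.
\]
It remains to use $a-1-\log a\ge c\Psi(|a-1|)$.
\end{proof}

The same remainder term appears in quantitative transport inequalities \cite{CE}. Next we compare the functions $w$ on consecutive sections, following the scheme of Jian and Wang \cite{JW}.

\begin{lemma}\label{flat}
Assume $(\mathbf O_\eps)$. Fix $x\in U_3$, and let $t_k=4^{-k}t_0$ and $S_k=S(x,t_k)$. There are positive definite matrices $M_k$, $k\ge1$, with $\lambda\le\det M_k\le\Lambda$, such that:
\begin{itemize}
\item[(a)] $B_c\subset t_k^{-1/2}M_k^{1/2}(S_k-x)\subset B_C$;
\item[(b)] $(1+C\eps)^{-1}M_k\le M_{k+1}\le(1+C\eps)M_k$;
\item[(c)] $E_k:=|D^2\phi-M_k|_{M_k}$ satisfies $\fint_{S_k}\Psi(E_k)\le C\eps^2$ for $k\ge k_\eps$, where $k_\eps\ge2$ depends only on $\eps$.
\end{itemize}
\end{lemma}

\begin{proof}
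Let $w_k$ be the function of Lemma \ref{compare} for the section $S_{k-1}$, and set
\[
M_k=D^2w_k(x),\qquad\beta_k=t_k^{1/2}\sup_{S_k}|D^3w_k|_{M_k}.
\]
The numbers $\beta_k$ and the assertions are invariant under normalization. We may thus fix $k$ and suppose that $S_{k-1}=U_6$, $S_k=U_{3/2}$ and $S_{k+1}=U_{3/8}$.

By the interior estimates of Pogorelov, Evans--Krylov and Schauder (see \cite{G,L}), we have $cI\le D^2w_k\le CI$ in $U_3$ and $\|w_k\|_{C^4(U_3)}\le C$. The same holds for $w_{k+1}$ in $U_{3/4}$. This gives (a) and $\beta_k\le C$.

In $U_{3/4}$ the difference $v=w_{k+1}-w_k$ solves
\[
\Big(\int_0^1\cof(D^2w_k+sD^2v)\,ds\Big):D^2v=g_{S_k}-g_{S_{k-1}}.
\]
The coefficients are uniformly elliptic and bounded in $C^2$. The right side is a constant of size at most $C\eps$. Moreover $\|D^2v\|_{L^1(U_{3/4})}\le C\eps$ by Lemma \ref{compare}, so $\|v-\ell\|_{L^1(U_{3/4})}\le C\eps$ for some affine $\ell$ by Poincar\'e's inequality. Interior estimates now give $|D^2v|+|D^3v|\le C\eps$ in $S_{k+1}$. This proves (b), and also
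\[
\beta_{k+1}\le\tfrac12(1+C\eps)^{3/2}(\beta_k+C\eps)\le\tfrac23\beta_k+C\eps.
\]
Thus $\beta_k\le C\eps$ once $(2/3)^k\le\eps$. On $S_k$ we have $E_k\le C|\cH_{w_k}(\phi-w_k)|+C\beta_k$, so (c) follows from Lemma \ref{compare}.
\end{proof}

\subsection{Higher integrability}\label{sub42}
The next lemma is a form of the Fefferman--Stein inequality \cite{FS}. We include the proof because the linear growth of the constant in $q$ is essential.

\begin{lemma}\label{FS}
Let $2\le q<\infty$ and $0<\bar t\le t_0$. Let $F,G\in L^q(U_4)$ be nonnegative, with $F=0$ outside $U_3$. Suppose that $\mo(F,S)\le\inf_SG$ for all $S=S(x,t)$ with $x\in U_3$ and $t\le\bar t$. Then
\[
\|F\|_{L^q}\le Cq\|G\|_{L^q}+C\bar t^{-n/2}\|F\|_{L^1}.
\]
\end{lemma}

\begin{proof}
Let $\tau>\tau_0:=C_0\bar t^{-n/2}\|F\|_{L^1}$ and $\Sigma=\{F>\tau\}$. If $C_0$ is large, then $\Sigma$ fills less than half of $S(x,t)$ whenever $x\in U_3$ and $\bar t/\kappa\le t\le\bar t$. For almost every $x\in\Sigma$, take the largest $t\le\bar t$ for which it fills exactly half. By (P3) we obtain disjoint sections $S_i$ whose enlargements $S_i^*$ cover almost all of $\Sigma$, with
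\[
|\Sigma\cap S_i|=\tfrac12|S_i|,\qquad|\Sigma\cap S_i^*|\le\tfrac12|S_i^*|.
\]
The second property gives $(a-\tau)_+\le2\fint_{S_i^*}|F-a|$ for every $a\in\R$. Hence
\[
\int(F-\tau)_+\le3\sum_i|S_i^*|\mo(F,S_i^*)\le C\sum_i\int_{\Sigma\cap S_i}G\le C\int_{\{F>\tau\}}G.
\]
Multiply by $(\tau-\tau_0)^{q-2}$ and integrate over $\tau>\tau_0$. With $F_0=(F-\tau_0)_+$, the result is $\int F_0^q\le Cq\int F_0^{q-1}G$. H\"older's inequality finishes the proof.
\end{proof}

We apply it first to $\phi$, in the manner of Gurov and Reshetnyak \cite{GR}.

\begin{lemma}\label{phi}
There is a structural $c_1>0$ such that, if $s\ge2$ and $(\mathbf O_{c_1/s})$ holds, then $\|D^2\phi\|_{L^s(U_1)}\le C_s$.
\end{lemma}

\begin{proof}
Put $\eps=c_1/s$. Let $S=S(x,t)$ with $x\in U_3$, $t_{k+1}<t\le t_k$ and $k\ge k_\eps$, and let $m=\tr M_k$. Since $|\Delta\phi-m|\le mE_k$, Lemma \ref{flat}(c) and (P1) give
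\[
\fint_S|\Delta\phi-m|\le C\eps m,\qquad m\le2\fint_S\Delta\phi\le Ct^{-n/2}.
\]
Let $\zeta=\dist(\cdot,\R^n\setminus U_3)^N$ with $N=n/(2\mu)$, and let $\zeta_0=\inf_S\zeta$. From (P2) and the inequality $(d+d')^N\le(1+\eps)d^N+C_\eps(d')^N$, we get $\zeta-\zeta_0\le\eps\zeta_0+C_\eps t^{n/2}$ on $S$. So $F=\zeta\Delta\phi$ satisfies
\[
\mo(F,S)\le\fint_S(\zeta-\zeta_0)\Delta\phi+\zeta_0\fint_S|\Delta\phi-m|\le C\eps\fint_SF+C_\eps.
\]
Lemma \ref{FS}, with $G=C\eps\cM F+C_\eps$ and $\bar t=t_{k_\eps}$, yields $\|F\|_{L^s}\le Cc_1\|F\|_{L^s}+C_s$. Choose $c_1$ so that $Cc_1\le1/2$, and note that $\zeta\ge c$ on $U_1$.
\end{proof}

\begin{proposition}\label{large}
There is a structural $c_0\in(0,c_1]$ such that \eqref{local} holds whenever $q>2$ and $(\mathbf O_{c_0/q})$ is satisfied.
\end{proposition}

\begin{proof}
Suppose first that $q\ge8$ and that $(\mathbf O_\eps)$ holds with $\eps=c_2/q$, where $c_2\le c_1/(21n)$ will be chosen small. By Lemma \ref{ext}, it suffices to prove $\|F\|_{L^q}\le C_q\|f\|_{L^q}$ for $u$ vanishing outside $U_3$, where $F=|\cH u|$ and $f=\cL u\in L^q$. Note that $F\in L^q$, because $u=\cG f$. Fix $x\in U_3$, use the notation of Lemma \ref{flat}, and let $k\ge k_\eps$.

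\smallskip
\textbf{Step 1.} We claim that
\begin{equation}\label{Ek}
\fint_{S_k}E_k^{21n}\le C,\qquad\Big(\fint_{S_k}(E_k+E_k^{n-1})^{3/2}\Big)^{2/3}\le C\eps.
\end{equation}
For the first bound, normalize $S(x,6t_k)$. Then $S_k$ becomes $U_1$, and $M_k$ becomes comparable to $I$ by Lemma \ref{flat}(a). So Lemma \ref{phi} applies with $s=21n$. For the second, the set $\{E_k\le1\}$ is handled by Lemma \ref{flat}(c) and Jensen's inequality. Its complement in $S_k$ has measure at most $C\eps^2|S_k|$, whence
\[
\fint_{S_k}\chi_{\{E_k>1\}}E_k^{3(n-1)/2}\le(C\eps^2)^{3/4}\Big(\fint_{S_k}E_k^{6(n-1)}\Big)^{1/4}\le C\eps^{3/2}.
\]

\textbf{Step 2.} With $P$ ranging over constant symmetric matrices, define
\[
\omega_k=\inf_P\fint_{S_k}|D^2u-P|_{M_k},\qquad R_k=\eps\Big(\fint_{S_k}F^7\Big)^{1/7}+\Big(\fint_{S_k}|f|^7\Big)^{1/7}.
\]
We claim that, for a structural integer $j$,
\begin{equation}\label{decay}
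\mo(F,S_k)\le\omega_k+CR_k,\qquad\omega_{k+j}\le\tfrac12\omega_k+CR_k.
\end{equation}
Use the coordinates $y=t_k^{-1/2}M_k^{1/2}(z-x)$ and divide $u$ and $\phi$ by $t_k$. Then $B_c\subset S_k\subset B_C$, the norm $|\cdot|_{M_k}$ on Hessians becomes Euclidean, and $E_k=|D^2\phi-I|$. The values of $F$ are unchanged, and $f$ is divided by $\det M_k\in[\lambda,\Lambda]$. Diagonalizing $D^2\phi$ shows that
\begin{equation}\label{FD}
\big||D^2u|-F\big|\le E_kF.
\end{equation}
Together with \eqref{Ek}, this gives the first part of \eqref{decay}. Since $\frac16=\frac1{42}+\frac17$, it also gives $\|D^2u\|_{L^6(S_k)}\le C\|F\|_{L^7(S_k)}$.

Now $\Delta u=f+(I-\Phi):D^2u$ and $|I-\Phi|\le C(E_k+E_k^{n-1})$. Since $\frac56=\frac23+\frac16$, \eqref{Ek} implies $\|\Delta u\|_{L^{6/5}(S_k)}\le CR_k$. Let $v$ be the Newtonian potential of $\chi_{S_k}\Delta u$. Then $\|D^2v\|_{L^1(S_k)}\le CR_k$ by the classical Calder\'on--Zygmund inequality in $L^{6/5}$. The function $h=u-v$ is harmonic in $S_k\supset B_c$, so $|D^3h|\le C(\omega_k+R_k)$ in $B_{c/2}$.

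Let $\gamma=1+C\eps$ be the factor in Lemma \ref{flat}(b). We may assume $\gamma^{3/2}\le4/3$. By parts (a) and (b) of that lemma, $S_{k+j}\subset B_{C2^{-j}\gamma^{j/2}}$, and $|\cdot|_{M_{k+j}}\le\gamma^j|\cdot|_{M_k}$ on matrices. Taking $P=D^2h(0)$, we find for large $j$
\[
\omega_{k+j}\le C(2/3)^j(\omega_k+R_k)+C\gamma^j2^{nj}R_k.
\]
A large structural $j$ gives the second part of \eqref{decay}.

\smallskip
\textbf{Step 3.} For $k_\eps\le k<k_\eps+j$ we have $\omega_k\le C_\eps\|F\|_{L^2}$, by \eqref{FD} and \eqref{Ek}. Iterating \eqref{decay}, we get
\[
\mo(F,S_k)\le C\max_{k_\eps\le i\le k}R_i+C_\eps\|F\|_{L^2}\qquad(k\ge k_\eps).
\]
If $t_{k+1}<t\le t_k$, then $\mo(F,S(x,t))\le C\mo(F,S_k)$, and $S(x,t)\subset S_i$ for $i\le k$. So Lemma \ref{FS} applies with $\bar t=t_{k_\eps}$ and
\[
G=C\eps\big(\cM(F^7)\big)^{1/7}+C\big(\cM(|f|^7)\big)^{1/7}+C_\eps\|F\|_{L^2}.
\]
As $q/7\ge8/7$, it gives
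\[
\|F\|_{L^q}\le Cc_2\|F\|_{L^q}+C_q\big(\|f\|_{L^q}+\|F\|_{L^2}\big).
\]
Fix $c_2$ with $Cc_2\le1/2$ and use \eqref{L2}. This proves \eqref{local} for $q\ge8$.

Finally set $c_0=c_2/4$. If $2<q<8$, then $(\mathbf O_{c_0/q})$ implies $(\mathbf O_{c_2/8})$, so \eqref{local} holds with exponent $8$. By \eqref{L1}, \eqref{L2} and interpolation, $T$ maps $L^q(U_4)$ to $L^q(U_1)$ with structural norm. For general $u$, write $u=\cG\cL u+h$, and estimate the homogeneous solution $h$ by \eqref{local} with exponent $8$.
\end{proof}

\subsection{$W^{2,p}$ estimates}
We return to the domain $\Omega$ and first record the a priori estimate.

\begin{theorem}\label{apriori}
Assume $(\mathbf H)$ with $\phi\in C^\infty(\Omega)$. Let $\Omega'\Subset\Omega''\Subset\Omega$ and $1<q<\infty$. If $q>2$, assume that $\big(\fint_S|g-g_S|^2\big)^{1/2}\le c_0/q$ for all sections $S\subset\Omega''$ of diameter at most $\rho$. Then for $u\in W^{2,r}(\Omega'')$, $r>1$,
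\[
\|\cH_\phi u\|_{L^q(\Omega')}\le C\big(\|u\|_{L^1(\Omega'')}+\|\cL_\phi u\|_{L^q(\Omega'')}\big).
\]
If $q>2$, then also $\|D^2\phi\|_{L^q(\Omega')}\le C$. Here $C$ depends only on $n,\lambda,\Lambda,q$, $\dist(\Omega',\partial\Omega'')$ and, when $q>2$, on $\rho$.
\end{theorem}

\begin{proof}
For $x\in\Omega'$ and small $t$, we have $B_{ct}(x)\subset S(x,t)\subset B_{Ct^\mu}(x)$, where $c,C$ now depend also on $\dist(\Omega',\partial\Omega'')$; see \cite[Chapter 3]{G}. Fix $t$ so small that each $S(x,6t)$ is compactly contained in $\Omega''$ and, if $q>2$, has diameter at most $\rho$. The maps normalizing these sections, and their inverses, are bounded in terms of the listed quantities. Apply Proposition \ref{small}, or Proposition \ref{large} and Lemma \ref{phi}, and cover $\Omega'$ by a controlled number of balls $B_{ct}(x)$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{rate}]
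For Theorem \ref{rate}, take $\lambda=1/2$, $\Lambda=3/2$ and $c=\min\{1/2,c_0/(4n)\}$.

Extend $g$ outside $\Omega$ by $\lambda$ (by $1$ for Theorem \ref{rate}) and let $g_k$ be its mollifications. The solutions $\phi_k$ of $(\mathbf H)$ with densities $g_k$ are smooth in $\Omega$, by \cite{C} and Schauder theory. By the stability theorem of De Philippis and Figalli \cite{DF2}, $L^1$ convergence of densities with values in $[\lambda,\Lambda]$ implies $\phi_k\to\phi$ in $W^{2,1}_{loc}(\Omega)$. We may thus assume that $D^2\phi_k\to D^2\phi$ almost everywhere. Let $\Omega''$ be a smooth domain with $\Omega'\Subset\Omega''\Subset\Omega$, whose boundary is at distance at least $\frac14\dist(\Omega',\partial\Omega)$ from both $\Omega'$ and $\partial\Omega$.

We claim that $e_k:=(\Phi_k-\Phi):D^2u\to0$ in $L^{r_1}(\Omega'')$ for some $r_1\in(1,2]$. In Theorem \ref{main}, the $g_k$ are locally equicontinuous. So Theorem \ref{apriori} applies to $\phi_k$ with every exponent, uniformly for large $k$. Hence $D^2\phi_k$ is bounded in every $L^s_{loc}$, and $\Phi_k\to\Phi$ in every $L^s_{loc}$, $s<\infty$. Any $r_1\in(1,2]$ with $r_1<r$ will do. In Theorem \ref{rate}, Theorem \ref{apriori} applies with the exponents $q$ and $4n$. So $\Phi_k\to\Phi$ in $L^4_{loc}$, and $r_1=4/3$ will do.

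Let $v_k\in W^{2,r_1}(\Omega'')\cap W^{1,r_1}_0(\Omega'')$ solve $\cL_{\phi_k}v_k=e_k$. The proof of \eqref{L1}, with barrier $-\phi_k$, shows that $v_k\to0$ in $L^1(\Omega'')$. By Theorem \ref{apriori} with exponent $r_1$, we get $\cH_{\phi_k}v_k\to0$ in $L^{r_1}(\Omega')$. Along a subsequence, therefore, $\cH_{\phi_k}(u-v_k)\to\cH_\phi u$ almost everywhere in $\Omega'$. Since $\cL_{\phi_k}(u-v_k)=f$, Theorem \ref{apriori} with exponent $q$ and Fatou's lemma give \eqref{rel}. When $q\le2$, the constant in this last step does not involve the modulus of continuity of $g$.

Finally, $|D^2u|\le|D^2\phi|\,|\cH_\phi u|$, and so
\[
\|D^2u\|_{L^p(\Omega')}\le\|D^2\phi\|_{L^s(\Omega')}\|\cH_\phi u\|_{L^q(\Omega')},\qquad\frac1s=\frac1p-\frac1q.
\]
In Theorem \ref{main}(i) and Theorem \ref{rate}, the first factor is bounded by Theorem \ref{apriori} with exponent $\max\{s,4n\}$ and Fatou's lemma. In Theorem \ref{main}(ii) we have $s\le1+\delta$. There we use the bound $\|D^2\phi\|_{L^{1+\delta}(\Omega')}\le C$ of \cite{DFS,Sch}, which holds under $(\mathbf H)$ alone, with $\delta$ structural and $C=C(n,\lambda,\Lambda,\dist(\Omega',\partial\Omega))$.
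\end{proof}

\section{Sharpness of the exponents}\label{sec5}

The examples are built by iterated lamination, as in \cite{F,AFS}. The method was applied to $\phi$ alone in \cite{LYYZ}. Here we laminate the pair $(\phi,u)$ along segments on which the linearized equation is preserved.

\subsection{Laminates for the pair $(\phi,u)$}
Let $Z=(M,U)$ be a pair of symmetric matrices. A \emph{splitting} of $Z$ consists of $\xi\in\R^n$, $b\in\R$, and two numbers $s,s'$ of opposite signs. Its \emph{segment} is the set of pairs
\[
(M_\sigma,U_\sigma)=(M+\sigma\,\xi\otimes\xi,\ U+\sigma b\,\xi\otimes\xi),\qquad\sigma\text{ between }s\text{ and }s'.
\]
Its \emph{successor} is $(M_s,U_s)$, and its \emph{weight} is $\vartheta=|s'|/(|s|+|s'|)$.

\begin{lemma}\label{lam}
For $1\le i\le m$, let $Z_i$ be the successor of $Z_{i-1}$ in a splitting of weight $\vartheta_i$. Given a ball $B$ and $\eta>0$, there are $\psi,v\in C_c^\infty(B)$, bounded by $\eta$, such that $Z_0+(D^2\psi,D^2v)$ is everywhere within $\eta$ of the union of the segments, and equals $Z_m$ on an open subset of $B$ of measure at least $|B|\prod(\vartheta_i/2)$.
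\end{lemma}

\begin{proof}
Consider one splitting of a pair $Z$ on a bounded open set $O$. There is a smooth $1$-periodic function $h$ such that $h''$ lies between $s$ and $s'$ and equals $s$ on an interval of length $3\vartheta/4$. Take $\zeta\in C_c^\infty(O)$ with $0\le\zeta\le1$ and $\zeta=1$ on an open set of measure at least $\frac9{10}|O|$. Put $\psi=j^{-2}\zeta(x)h(j\xi\cdot x)$ and $v=b\psi$. Then
\[
D^2\psi=\zeta\,h''(j\xi\cdot x)\,\xi\otimes\xi+O(1/j),
\]
with no error where $\zeta$ is locally constant. For large $j$, the pair $Z+(D^2\psi,D^2v)$ is thus close to the segment, and equals the successor on an open set of measure at least $\vartheta|O|/2$. Repeat the construction in that set.
\end{proof}

We use $2\times2$ matrices, identified with $M\oplus I_{n-2}$ and $U\oplus0$. Call $(M,U)$ \emph{admissible} if $M>0$, $U\ne0$ and $\tr(M^{-1}U)=0$. Then $A=M^{-1/2}UM^{-1/2}$ has eigenvalues $\pm a$, where $a>0$ and $a^2=|\det U|/\det M$. For a unit vector $e\in\R^2$, choose
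\[
\xi=M^{1/2}e,\quad b=Ae\cdot e,\qquad\text{and put}\quad y=\xi_1^2/M_{11},\quad z=b^2/a^2.
\]
In the basis $(e,e^\perp)$ we have, with $b^2+b'^2=a^2$,
\[
M^{-1/2}M_\sigma M^{-1/2}=\begin{pmatrix}1+\sigma&0\\0&1\end{pmatrix},\qquad
M^{-1/2}U_\sigma M^{-1/2}=\begin{pmatrix}(1+\sigma)b&b'\\b'&-b\end{pmatrix}.
\]
Hence $(M_\sigma,U_\sigma)$ is admissible for all $\sigma>-1$, and
\begin{equation}\label{rules}
\frac{\det M_\sigma}{\det M}=1+\sigma,\qquad\frac{(M_\sigma)_{11}}{M_{11}}=1+\sigma y,\qquad\frac{\det U_\sigma}{\det U}=1+\sigma z.
\end{equation}
If $e=(\cos\theta,\sin\theta)$, then $y=\cos^2(\theta-\theta_1)$ and $z=\cos^2(2\theta-\theta_2)$ for some $\theta_1,\theta_2$. Since $\sin^2(\pi/8)>1/10$, each of $y,z$ lies in $[\frac1{10},\frac9{10}]$ on more than half of the circle. So there is a direction for which both do. We call such a direction \emph{generic}.

\subsection{Proof of Theorem \ref{sharp}}
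We begin with (b) and (c). In both cases we start from $Z_0=(I,\operatorname{diag}(1,-1))$.

\smallskip
\textbf{The splittings for (b).} Let $K\ge2$. From an admissible pair with $\det M=1$, perform two consecutive splittings in generic directions. The first has $(s,s')=(K-1,-\frac12)$ and the second has $(s,s')=(\frac1K-1,1)$. Their weights are at least $\frac1{2K}$ and $\frac12$. By \eqref{rules}, $\det M$ stays in $[\frac12,2K]$ on the segments and returns to $1$. Each of $M_{11}$ and $|\det U|$ is multiplied by at least $K/10$ in the first splitting and by at least $1/10$ in the second. After $k$ such cycles,
\[
M_{11}\ge(K/100)^k,\qquad a^2\ge(K/100)^k.
\]
Make one more generic splitting, with $s=-s'=\pm\frac12$. For one choice of sign,
\[
|(U_s)_{11}|\ge\tfrac12|b|\xi_1^2\ge aM_{11}/100,
\]
while $a^2$ decreases at most by a factor $3$. So the final pair satisfies
\[
|U|\ge\tfrac1{100}(K/100)^{3k/2},\qquad|U|_M\ge\tfrac12(K/100)^{k/2},
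\]
and $W_k:=\prod(\vartheta_i/2)\ge\frac14(16K)^{-k}$. Since $3p/2>1$ and $q/2>1$, we can fix $K$ so large that
\begin{equation}\label{blow}
W_k|U|^p\to\infty,\qquad W_k|U|_M^q\to\infty\qquad(k\to\infty).
\end{equation}
We take $\lambda=1/3$ and $\Lambda=3K$.

\smallskip
\textbf{The splittings for (c).} Let $\tau=\eps/4$. A cycle now consists of a splitting with $z=1$ and $s=-s'=\tau$, followed by one with $z=0$ and $s=-s'=-\tau/(1+\tau)$. Then $\det M$ stays in $[1-\tau,1+2\tau]$ and returns to $1$. After $k$ cycles, $W_k=16^{-k}$, and both $|U|^2$ and $|U|_M^2$ are at least $|\det U|=(1+\tau)^k$. Since $\log(1+\tau)\ge\eps/5$ and $\log16<3$, \eqref{blow} holds for $p,q\ge30/\eps$.

\smallskip
\textbf{Conclusion of (b) and (c).} Fix $k$, apply Lemma \ref{lam} in $B_{1/2}$, and set
\[
\phi_k=\tfrac12(|x|^2-1)+\psi,\qquad\bar u=\tfrac12(x_1^2-x_2^2)+v.
\]
The segments form a compact set of admissible pairs. Hence, for small $\eta$, the function $\phi_k$ satisfies $(\mathbf H)$, and
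\[
C_k^{-1}I\le D^2\phi_k\le C_kI,\qquad|\cL_{\phi_k}\bar u|\le C_k\eta,
\]
with $C_k$ independent of $\eta$. Let $u_k$ solve $\cL_{\phi_k}u_k=0$ in $B_1$ with $u_k=\bar u$ on $\partial B_1$. Then $u_k\in C^\infty(\overline{B_1})$ and $|u_k|\le1$. Lemma \ref{MT} gives $\|D^2(u_k-\bar u)\|_{L^2(B_1)}\le C_k'\eta$.

On a set of measure at least $W_k|B_{1/2}|$, the pair $(D^2\phi_k,D^2\bar u)$ equals the final pair $(M,U)$. If $\eta$ is small enough, then $|D^2u_k|\ge|U|/2$ and $|\cH_{\phi_k}u_k|\ge|U|_M/2$ on at least half of this set. Now \eqref{blow} proves (b) and (c).

\smallskip
\textbf{Proof of (a).} For $k\ge0$, let
\[
\tau_k=\frac1{k+10},\qquad m_k=\prod_{i<k}(1+\tau_i),\qquad M^k=\operatorname{diag}(m_k,1/m_k).
\]
Then $m_k\to\infty$. Take $U=0$ and $b=0$. Two splittings, with $\xi=M^{1/2}e_1$ and then $\xi=M^{1/2}e_2$, and with $s,s'$ as in (c) for $\tau=\tau_k$, lead from $M^k$ to $M^{k+1}$.

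Start from $\frac12(|x|^2-1)$ and the ball $B^0=B_{1/2}$. Suppose the Hessian equals $M^k$ in a ball $B^k$. By Lemma \ref{lam} we can add a function in $C_c^\infty(B^k)$, bounded by $2^{-k}$, so that the sum is convex, its Hessian determinant is within $3\tau_k$ of $1$ in $B^k$, and its Hessian equals $M^{k+1}$ in a ball $B^{k+1}\Subset B^k$ of at most half the radius.

The uniform limit $\phi$ is smooth away from the common point of the balls, and $\det D^2\phi$ tends to $1$ at that point. By weak continuity of Monge--Amp\`ere measures, $\phi$ satisfies $(\mathbf H)$ with $g$ continuous. For each $k$, we have $D^2\phi=M^k$, and so $\Phi_{11}=1/m_k$, on a nonempty open set $O_k\subset B^k$ near $\partial B^k$.

Suppose \eqref{euc} held with $p=q$. Apply it to $u=j^{-2}\zeta\cos(jx_1)$, where $0\ne\zeta\in C_c^\infty(O_k)$, and let $j\to\infty$. This gives $1\le C'/m_k$, which is false for large $k$.\qed

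\end{document}
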